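\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{example}[rem]{Example}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Deciding the integrability of rational maps of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F80; Secondary 37P30, 14E05, 14Q10}

\begin{abstract}
We bound the degree of a primitive rational first integral of a dominant rational self-map of the projective plane in terms of the degree of the map alone, provided that its iterates have unbounded degree. The bound is linear for birational maps. For non-invertible maps it comes from estimating the canonical height of the critical points on the generic fibre. As an application, we give an algorithm that decides whether a plane rational map with algebraic coefficients has a rational first integral, and computes all of them.
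\end{abstract}

\maketitle
{\it Keywords}: Rational Map, First Integral, Canonical Height, Poincar\'e Problem.

\section{Introduction}

Poincar\'e asked how to recognize whether a polynomial differential equation in the plane has a rational first integral. The question becomes finite once the degree of the integral is bounded. There are such bounds under hypotheses on the singularities \cite{CL,Car} but not in general \cite{LN}, and a decision procedure was found only recently by Huang, Liu and Zhang \cite{HLZ}.

We study the same question in discrete time. Let $\phi:\PP^2\dashrightarrow\PP^2$ be a dominant rational map of degree $d$. We denote by $d_k$ the degree of the iterate $\phi^k$ and by $\lambda\leq d^2$ the topological degree of $\phi$. A \emph{first integral} of $\phi$ is a non-constant rational function $f$ such that $f\circ\phi=f$. It is \emph{primitive} if its general level curve is irreducible.

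First integrals of a given degree can be found by elimination, and there are practical searches based on discrete Darboux polynomials \cite{GM,Cel}. A search that fails, however, says nothing about higher degrees. For birational maps, the existence of invariant pencils is governed by the growth of $d_k$ \cite{DF}. The invariant pencils of holomorphic endomorphisms of $\PP^2$ were classified by Dabija and Jonsson \cite{DJ}. For non-invertible maps with indeterminacy points, a necessary condition for integrability is that the dynamical degree $\lim d_k^{1/k}$ be equal to $\lambda$. This condition is not sufficient \cite{KPR}, and Xie's algorithm \cite{Xie} only approximates the limit. We know of no earlier degree bound or decision procedure for these maps.

Our first result concerns the invertible case. Here $c_0>0$ is an explicit absolute constant (Lemma \ref{lem:ell}).

\begin{teo}\label{teo:bir}
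Let $\phi$ be a birational map of $\PP^2_{\C}$ of degree $d$ such that $(d_k)$ is unbounded. Then every primitive first integral $f$ of $\phi$ satisfies
\[ \deg f\leq \max\left(2(d-1),\sqrt{(d-1)/c_0}\right). \]
\end{teo}

Theorem \ref{teo:bir} is close to the work of Blanc and D\'eserti \cite{BD}, who relate the invariant pencil to the asymptotic growth of $d_k$. The main new point is the non-invertible case, which needs no further hypothesis.

\begin{teo}\label{teo:noninv}
There is a computable function $c:\mathbb{N}\to\mathbb{N}$ with the following property. If $\phi$ is a dominant non-invertible rational self-map of $\PP^2_{\C}$ of degree $d$, then every primitive first integral $f$ of $\phi$ satisfies $\deg f\leq c(d)$.
\end{teo}

These bounds involve neither the coefficients of $\phi$ nor a resolution of its indeterminacy points. In particular, the examples of Lins Neto \cite{LN} have no counterpart among maps with unbounded degree sequence.

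The idea of the proof is to view $\phi$ as an endomorphism of the generic fibre of $f$, which is a curve over $\C(f)$. By the Hodge index theorem, every plane curve of small degree, and every exceptional divisor, defines a point of canonical height $O(1/\deg f)$. So it suffices to find one such point whose height is bounded from below. A general line will do if the endomorphism is isotrivial or comes from an elliptic curve, and then $\deg f=O(d^3)$. In the remaining case we use a critical point, together with the rigidity theorems of Thurston and McMullen. In that case the bound is produced by an algorithm, and we do not give a closed formula for it.

We then settle the decision problem.

\begin{teo}\label{teo:main}
There is an algorithm that decides whether a dominant rational self-map $\phi$ of $\PP^2$ defined over $\Qbar$ has a first integral, and that computes generators of the field $\C(x,y)^{\phi}$ of invariant rational functions.
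\end{teo}

By a theorem of Amerik and Campana \cite{AC}, the same algorithm decides whether some point of $\PP^2(\C)$ has a Zariski dense orbit. It also extends to several maps.

\begin{cor}\label{cor:semi}
Given finitely many dominant rational self-maps of $\PP^2$ defined over $\Qbar$, one can compute the field of their common invariants. In particular, one can compute the intersection of the fixed fields of two given finite groups of birational maps.
\end{cor}

\section{Setting}\label{sec:setting}

In Sections \ref{sec:setting}--\ref{sec:noninv} we fix a dominant rational map $\phi$ of $\PP^2_\C$ with $(d_k)$ unbounded, and a primitive first integral $f$ of degree $N$. Notice that $(d_k)$ is always unbounded if $\lambda\geq2$, since $d_k^2\geq\lambda^k$.

A \emph{model} is a smooth projective surface with a birational morphism to $\PP^2$. Let $\mathcal N$ be the direct limit, under pull-back, of the real N\'eron--Severi spaces of all models. The map $\phi$ induces a linear map $\phi^*$ of $\mathcal N$ that preserves nef classes and satisfies
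\[ (\phi^k)^*=(\phi^*)^k,\qquad \phi^*u\cdot\phi^*v=\lambda\,(u\cdot v). \]
We refer to \cite{BFJ,Can} for this formalism, and for its use in estimating degrees. Let $H$ be the class of a line and $F$ the class of a fibre of $f$. Then
\[ H^2=1,\quad H\cdot F=N,\quad F^2=0,\quad \phi^*F=F,\quad H\cdot(\phi^k)^*H=d_k. \]

\begin{lem}\label{lem:growth}
If $\lambda=1$, then $d_k-1\leq k^2(d-1)$ for all $k\geq1$. If $\lambda\geq2$, then
\[ \lambda^k/2\leq d_k\leq 7d\,\lambda^k\qquad\text{for all }k\geq 1. \]
\end{lem}

\begin{proof}
By the Hodge index theorem, $\|v\|=\sqrt{-v^2}$ is a seminorm on $F^{\perp}$. Let $T=\lambda^{-1}\phi^*$. Since $\phi^*F=F$, we have $Tv\cdot F=v\cdot F$ for every $v\in \mathcal N$. Moreover $\|Tv\|=\lambda^{-1/2}\|v\|$ for $v\in F^\perp$. Thus $T^kH-H\in F^\perp$ and
\[ \|T^kH-H\|^2=2d_k\lambda^{-k}-1-\lambda^{-k},\qquad
\|T^kH-H\|\leq\|TH-H\|\sum_{j=0}^{k-1}\lambda^{-j/2}. \]
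For $\lambda=1$ this is the first claim. For $\lambda\geq2$, the lower bound holds because $\|T^kH-H\|^2\geq0$. Since $\|TH-H\|^2\leq2d/\lambda$, we also obtain
\[ d_k\lambda^{-k}\leq \frac{d}{(\sqrt\lambda-1)^2}+1\leq7d. \qedhere \]
\end{proof}

\begin{defi}
Let $E$ be a prime divisor on a model. We set $\deg^+E=1$ if $E$ is contracted to a point of $\PP^2$. Otherwise, $\deg^+E$ is the degree of its image.
\end{defi}

\begin{rem}\label{rem:nef}
The class $(\deg^+E)H-E$ is effective: pull back the image of $E$ if it is a curve, and a line through it if it is a point. Hence every nef class $D$ on the same model satisfies $D\cdot E\leq(\deg^+E)(D\cdot H)$.
\end{rem}

Let $K=\C(f)$, and let $C$ be the smooth projective curve over $K$ with function field $\C(x,y)$. It is geometrically connected because $f$ is primitive. The map $\phi$ induces an endomorphism $\varphi$ of $C$ of degree $\lambda$ and of infinite order. Therefore $C$ has genus $0$ or $1$. In the first case $C\cong\PP^1_K$, by Tsen's theorem.

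We normalize heights over the function field $K'$ of a complex curve so that the height of an element of $K'$ is its degree. A subscript indicates the field, and the default is $K$. Thus heights relative to a finite extension $K'$ of $K$ are $[K':K]$ times the heights relative to $K$.

\begin{defi}
For $P\in C(\overline K)$, let $E_P$ be the corresponding horizontal prime divisor on a model where $f$ is a morphism. We define
\[ h(P)=\frac{H\cdot E_P}{N\,[K(P):K]}. \]
This is a Weil height attached to a $\mathbb{Q}$-divisor of degree one on $C$.
\end{defi}

On a model where $\phi^k$ is also a morphism, the projection formula gives
\begin{equation}\label{equ:proj}
h(\varphi^kP)=\frac{(\phi^k)^*H\cdot E_P}{N\,[K(P):K]}.
\end{equation}
Fix a line $\ell$ avoiding the countably many indeterminacy points of $f$ and of the maps $\phi^k$. The field $L=\C(\ell)$ is rational over $\C$ and has degree $N$ over $K$. The line defines a point $\sigma\in C(L)$, and Equation \eqref{equ:proj} becomes
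\begin{equation}\label{equ:line}
h_L(\varphi^k\sigma)=d_k/N.
\end{equation}

\begin{rem}\label{rem:NT}
Suppose that $C$ has genus one, and choose an origin $O\in C(\overline K)$. Let $\mathsf q$ be the N\'eron--Tate height attached to the divisor $(O)$. It is a non-negative quadratic form, an isogeny multiplies it by its degree, and $h=\mathsf q+O(1+\mathsf q^{1/2})$. We use the letter $\mathsf q$ for this height on any elliptic curve.
\end{rem}

\begin{lem}\label{lem:ell}
There is an explicit absolute constant $0<c_0\leq1/10$ with the following property. If $A$ is an elliptic curve over $\C(s)$ and $Q\in A(\C(s))$, then either $\mathsf q(Q)=0$ or $\mathsf q(Q)\geq c_0$.
\end{lem}

\begin{proof}
Suppose that the $j$-invariant of $A$ is not constant. Hindry and Silverman \cite[Theorem 0.2]{HS} proved that the height of a non-torsion point over $\C(s)$ is at least an explicit absolute constant times the degree of the minimal discriminant, which is a positive integer.

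If $j$ is constant, then $A$ becomes a constant curve over an extension of degree at most $6$. The height of $Q$ relative to that extension is the degree of a map between complex curves, hence an integer. Thus $\mathsf q(Q)$ is zero or at least $1/6$.
\end{proof}

The following examples explain the hypotheses of Theorems \ref{teo:bir} and \ref{teo:noninv}.

\begin{example}
Let $a>b>0$ be coprime integers. The linear map $(2^bx,2^ay)$ has the primitive first integral $x^a/y^b$, so there is no bound when $(d_k)$ is bounded. If $\zeta$ is a root of unity of order $e$, the invariants of $(\zeta x,y^2)$ are generated by $x^e$. So there is no bound in terms of $d$ for non-primitive integrals either. Both phenomena are handled in Section \ref{sec:decision}.
\end{example}

\section{Birational maps}

In this section $\lambda=1$. Theorem \ref{teo:bir} follows from the next two propositions.

\begin{pro}
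If $C$ has genus one, then $c_0N^2\leq d-1$.
\end{pro}

\begin{proof}
An automorphism of infinite order of a curve of genus one is a translation. So $\varphi$ is the translation by a $K$-point $Q$ of the Jacobian of $C$. If $\mathsf q(Q)=0$, then $\mathsf q(\sigma+kQ)$ does not depend on $k$. In that case $(d_k)$ would be bounded, by Equation \eqref{equ:line} and Remark \ref{rem:NT}. Hence $\mathsf q(Q)\geq c_0$ by Lemma \ref{lem:ell}.

Equation \eqref{equ:line} now gives $d_k/k^2\to N\mathsf q_L(Q)=N^2\mathsf q(Q)$. This limit is at most $d-1$ by Lemma \ref{lem:growth}.
\end{proof}

\begin{pro}
If $C$ has genus zero, then $N\leq2(d-1)$.
\end{pro}

\begin{proof}
If $\varphi$ were conjugate over $\overline K$ to a M\"obius map with complex coefficients, the heights in Equation \eqref{equ:line} would be bounded. Hence there are an extension $K'/K$ of degree $e\leq2$ and a coordinate $z$ on $C_{K'}$ such that $\varphi(z)=mz$ with $m\in K'\setminus\C$.

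Let $B$ be the smooth projective curve with function field $K'$. Choose a sequence of point blow-ups $Y\to B\times\PP^1_z$ such that the natural map $\pi:Y\dashrightarrow\PP^2$, which has degree $e$, and the map $\phi\circ\pi$ are both morphisms. Let $D_0$ and $D_1$ be the pull-backs of a general line by these two morphisms. They are horizontal, with equations $p(z)=0$ and $p(mz)=0$, where $p\in K'[z]$ has degree $N$ and $p(0)\neq0$. Therefore the function $r=p(mz)/p(z)$ satisfies
\[ \operatorname{div}r=D_1-D_0-V \]
for a vertical divisor $V$ with integer coefficients, and
\[ -V^2=-(D_1-D_0)^2=2e(d-1). \]

Consider the sections $S_0=\{z=0\}$ and $S_\infty=\{z=\infty\}$ of $Y\to B$. They are fixed pointwise by $\varphi$, so $\pi$ and $\phi\circ\pi$ agree on them. Thus $D_0$ and $D_1$ cut the same divisor on each of these sections. On the other hand, $r|_{S_0}=1$ and $r|_{S_\infty}=m^N$. Denoting by $V_b$ the part of $V$ over $b\in B$, we obtain
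\[ V_b\cdot S_0=0,\qquad V_b\cdot S_\infty=-N\ord_bm. \]

Write $V_b=aY_b+\sum a_i\mathcal E_i$ with integer coefficients, where $Y_b$ is the fibre and the $\mathcal E_i$ are the total transforms of the exceptional curves over $b$. We have $-V_b^2=\sum a_i^2$. A section meets $Y_b$ once, and its intersection number with each $\mathcal E_i$ is $0$ or $1$. It follows that
\[ N\,|\ord_bm|=|V_b\cdot(S_\infty-S_0)|\leq\sum|a_i|\leq-V_b^2. \]
Adding over $b$, we get $2N\leq2N\deg m\leq2e(d-1)\leq 4(d-1)$.
\end{proof}

\section{Non-invertible maps}\label{sec:noninv}

In this section $\lambda\geq2$. The \emph{canonical height} of $P\in C(\overline K)$ is
\[ \hat h(P)=\lim_{k\to\infty}\lambda^{-k}h(\varphi^kP). \]
In genus zero this is the height of Call and Silverman \cite{CS}, which does not depend on the choice of a Weil height of degree one. In genus one, $\varphi$ has a fixed point over $\overline K$. Taking it as the origin, $\varphi$ is an isogeny and $\hat h=\mathsf q$ by Remark \ref{rem:NT}.

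The next lemma is the source of all our bounds.

\begin{lem}\label{lem:small}
Every $P\in C(\overline K)$ satisfies $\hat h(P)\leq7d\,(\deg^+E_P)/N$. Moreover, the number $\tau=\hat h_L(\sigma)$ satisfies $0<\tau\leq7d/N$.
\end{lem}

\begin{proof}
The class $(\phi^k)^*H$ is nef. By Equation \eqref{equ:proj} and Remark \ref{rem:nef}, we have $h(\varphi^kP)\leq d_k(\deg^+E_P)/N$. Both claims now follow from Lemma \ref{lem:growth} and Equation \eqref{equ:line}.
\end{proof}

\begin{defi}
A rational function of degree $\lambda$ over $\overline K$ is \emph{isotrivial} if it is conjugate to one with complex coefficients. A rational function $R$ is a \emph{flexible Latt\`es map} if $R\circ\pi=\pi\circ\alpha$, where $\pi:A\to\PP^1$ is the quotient of an elliptic curve by $\pm1$, and $\alpha(z)=nz+t$ with $n\in\mathbb Z$, $n^2=\lambda$ and $2t=0$. We say that $\varphi$ is \emph{special} if $C$ has genus one, or if $C$ has genus zero and $\varphi$ is isotrivial or a flexible Latt\`es map.
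\end{defi}

\begin{pro}\label{pro:special}
If $\varphi$ is special, then $N\leq21\lambda d/c_0$.
\end{pro}

\begin{proof}
By Lemma \ref{lem:small}, it suffices to show that $\tau\geq c_0/(3\lambda)$. There are three cases.

\emph{Case $C$ of genus one.} The difference $Q=\varphi(\sigma)-\sigma$ is an $L$-point of the Jacobian of $C$. Taking a fixed point of $\varphi$ as the origin, we get $\mathsf q_L(Q)=\deg(\varphi-1)\,\tau>0$. Since $\deg(\varphi-1)\leq(\sqrt\lambda+1)^2\leq3\lambda$, Lemma \ref{lem:ell} gives $c_0\leq3\lambda\tau$.

\emph{Case $\varphi$ flexible Latt\`es.} We have $\hat h\circ\pi=2\mathsf q$. The four branch values of $\pi$ form the postcritical set of $\varphi$ \cite{Mil}, so this set is defined over $K$. It does not contain $\sigma$, because $\tau>0$. In a suitable coordinate $z$ over $L$, the point $\sigma$ is finite and the branch values are the roots of a quartic $p\in L[z]$. The curve
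\[ w^2=p(\sigma)\,p(z) \]
is defined over $L$, and over $\overline K$ it is isomorphic to $A$ as a double cover of $\PP^1$. Its two points over $\sigma$ are $L$-rational. They correspond to points $\pm z_0\in A$, so their difference is an $L$-point of the Jacobian of height $4\mathsf q_L(z_0)=2\tau$. Lemma \ref{lem:ell} gives $c_0\leq2\tau$.

\emph{Case $\varphi$ isotrivial.} Write $\varphi=\gamma^{-1}\circ\varphi_0\circ\gamma$ with $\varphi_0\in\C(z)$. The group $G$ of M\"obius maps commuting with $\varphi_0$ is finite \cite[Chapter 4]{Sil}. If it contains an element of order $n$, then $\varphi_0$ is conjugate to a map $z\,r(z^n)$ with $r$ non-constant, so $n\leq\lambda+1$. By the classification of the finite subgroups of $\mathrm{PGL}_2(\C)$, we have $|G|\leq\max(60,2\lambda+2)\leq30\lambda$.

The Galois conjugates of $\gamma$ lie in $G\gamma$. Hence $\gamma$ is defined over an extension $L'/L$ of degree at most $|G|$. Since $\varphi_0$ has constant coefficients, $\hat h_{L'}(\sigma)=[L':L]\tau$ is the degree of the function $\gamma(\sigma)\in L'$. It is therefore a positive integer, and $\tau\geq1/(30\lambda)\geq c_0/(3\lambda)$.
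\end{proof}

In the remaining case we replace the line by a critical point. The lower bound that we need is related to Ingram's comparison between the critical height and a moduli height over number fields \cite{Ing}. We prove it directly, since we need a computable constant.

\begin{pro}\label{pro:crit}
There is a computable rational number $\varepsilon(d,\lambda)>0$ such that, if $\varphi$ is not special, then it has a critical point $P\in C(\overline K)$ with $\hat h(P)\geq\varepsilon(d,\lambda)$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{teo:noninv} assuming Proposition \ref{pro:crit}]
If $\varphi$ is special, we apply Proposition \ref{pro:special}. Otherwise, let $P$ be the critical point given by Proposition \ref{pro:crit}. If $E_P$ is not exceptional, then the Jacobian of $\phi$, which has degree $3d-3$, vanishes along its image in $\PP^2$. In either case $\deg^+E_P\leq3d$, and Lemma \ref{lem:small} yields
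\[ N\leq\frac{21d^2}{\varepsilon(d,\lambda)}. \]
We conclude by taking the maximum of these bounds over $2\leq\lambda\leq d^2$.
\end{proof}

\subsection{Degrees of the multipliers}
From now on $C=\PP^1_K$. Given a rational function $R$ of degree $\lambda$, let $s_{n,i}(R)$ be the elementary symmetric functions of the multipliers of $R^n$ at its $\lambda^n+1$ fixed points, counted with multiplicity. They are regular functions of $R$, invariant under conjugation and defined over $\mathbb Q$ \cite[Chapter 4]{Sil}. In particular $s_{n,i}(\varphi)\in K$. We show that the degrees of these elements of $K$ are bounded independently of $N$.

\begin{lem}\label{lem:mult}
We have $\deg s_{n,i}(\varphi)\leq6d^{2n}(\lambda^n+1)$ for all $n$ and $i$.
\end{lem}

\begin{proof}
By Gauss's lemma, the height of a coefficient of a monic polynomial is at most the sum of the heights of its roots. So it suffices to prove the following: if $P$ is a fixed point of $\varphi^n$, then its multiplier $m\in K(P)=\C(E_P)$ has degree at most $6d^{2n}$ as a function on $E=E_P$. We may assume that $m$ is not constant.

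Let $\psi=\phi^n$, and let $D\leq d^n$ be its degree. If $E$ is not exceptional, then its image in $\PP^2$ is fixed pointwise by $\psi=[\Psi_0:\Psi_1:\Psi_2]$. It lies in the curves $X_i\Psi_j=X_j\Psi_i$, whose equations are not all trivial. Hence $\deg^+E\leq D+1$ in every case.

Choose an affine chart of $\PP^2$ that meets the image of $E$, with coordinates $(x,y)$, and let $\Omega=dx\wedge dy$. The Jacobian determinant $J=\psi^*\Omega/\Omega$ is a rational function of degree at most $3D$. Let $u$ be a uniformizer at the generic point of $E$. Since $f$ is not constant on $E$, we have
\[ \Omega=a\,u^{\nu-1}\,du\wedge df, \]
where $a$ is a unit along $E$ and $\nu\geq1$. Now $\psi^*f=f$, the map $\psi^*$ induces the identity on $\C(E)$, and $\psi^*u/u$ restricts to $m$ on $E$. Therefore
\[ J|_E=m^{\nu}. \]
We apply Remark \ref{rem:nef} to the class of a fibre of $J$, on a model where $J$ is a morphism. This gives
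\[ \deg m\leq\deg(J|_E)\leq3D(D+1)\leq6d^{2n}.\qedhere \]
\end{proof}

\subsection{Proof of Proposition \ref{pro:crit}}
We use three known results on rational functions of degree $\lambda\geq2$.
\begin{itemize}
\item[(a)] There is $n_0$ such that the functions $s_{n,i}$ with $n\leq n_0$ determine the conjugacy class of a map that is not flexible Latt\`es, up to finitely many choices (McMullen \cite[Corollary 2.3]{McM}).
\item[(b)] A non-isotrivial map over the function field of a complex curve, all of whose critical points are preperiodic, is a flexible Latt\`es map (Thurston's rigidity, see \cite[Theorem 2.2]{McM}).
\item[(c)] For a non-isotrivial map over such a field, a point has canonical height zero if and only if it is preperiodic (M. Baker \cite{MBak}).
\end{itemize}

Let $W$ be the variety of tuples $(R,c_1,\dots,c_{2\lambda-2})$ such that $R$ has degree $\lambda$, the iterate $R^4$ fixes $0$, $1$ and $\infty$, and $\sum c_i$ is the ramification divisor of $R$. We regard $W$ as a subvariety of $\PP^{2\lambda+1}\times(\PP^1)^{2\lambda-2}$ and measure degrees in the Segre embedding. Every rational function of degree at least two has a cycle of exact period four \cite{IBak}. Hence each conjugacy class is represented in $W$, and by at most
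\[ \mu=(\lambda^4+1)^3(2\lambda-2)! \]
points.

The flexible Latt\`es maps form a constructible set, which is described explicitly by the Legendre family of elliptic curves. Let $W^\circ$ be its complement in $W$. By (a), the map
\[ s=(s_{n,i})_{n\leq n_0}:W^\circ\to\mathbb A^r \]
has finite fibres. This property can be tested by quantifier elimination for each value of $n_0$, so a suitable $n_0$ is computable.

\emph{Step 1: a curve of bounded degree.} Assume that $\varphi$ is not special, and represent it by a point $w\in W^\circ(\overline K)$. The Galois conjugates of $w$ represent the same conjugacy class. So the field of definition $K'$ of $w$ satisfies $[K':K]\leq\mu$. Since $\varphi$ is not isotrivial, the Zariski closure of $w$ over $\C$ is an irreducible curve $Z$, and $\C(Z)\subset K'$.

The closure $\Gamma$ of $s(Z\cap W^\circ)$ is the rational curve parametrized by the functions $s_{n,i}(\varphi)\in\C(f)$. Its degree is bounded in terms of $d$ and $\lambda$, by Lemma \ref{lem:mult}. As $s$ has finite fibres, $Z$ is an irreducible component of the closure of the constructible set $s^{-1}(\Gamma)\subset W^\circ$. By elimination theory, we obtain a computable integer $M=M(d,\lambda)$ such that $\deg Z\leq M$.

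\emph{Step 2: a uniform escape time.} Let $\mathcal Z$ be the set of all irreducible curves of degree at most $M$ whose generic point lies in $W^\circ$. It is a constructible subset, defined over $\mathbb Q$, of a Chow variety. Each $Z'\in\mathcal Z$ carries a tautological map $R$ over $\C(Z')$, with marked critical points $c_i$.

The vector of coefficients of $R$ has height at most $M$ relative to $\C(Z')$. The usual resultant estimate gives
\[ |\deg R(z)-\lambda\deg z|\leq(2\lambda-1)M\qquad\text{for }z\in\PP^1(\C(Z')). \]
Hence the canonical height $\hat h_{Z'}$ of $R$ relative to $\C(Z')$ satisfies
\begin{equation}\label{equ:compare}
|\hat h_{Z'}(z)-\deg z|\leq3M.
\end{equation}

Let $\mathcal Z_k$ be the set of curves $Z'\in\mathcal Z$ such that $\deg R^j(c_i)\geq3M+1$ for some $i$ and some $j\leq k$. It is constructible and defined over $\mathbb Q$, since the degree of a function on a curve is the number of points of its general fibre.

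For any $Z'\in\mathcal Z$, the map $R$ is not flexible Latt\`es. It is not isotrivial either, because a conjugacy class meets $W$ in a finite set. By (b) and (c), some $c_i$ has positive canonical height. Thus $\mathcal Z$ is the increasing union of the sets $\mathcal Z_k$.

A countable cover of a complex constructible set by constructible subsets has a finite subcover. Hence $\mathcal Z=\mathcal Z_{k_0}$ for some $k_0$. We can compute $k_0$ by testing this equality for $k=1,2,\dots$ by quantifier elimination.

\emph{Step 3: conclusion.} We apply Step 2 to $Z$. By Equation \eqref{equ:compare}, there are $i$ and $j\leq k_0$ such that $\hat h_Z(R^j(c_i))\geq1$. So $\hat h_Z(c_i)\geq\lambda^{-k_0}$. Canonical heights are invariant under conjugation, so the critical point $P$ of $\varphi$ that corresponds to $c_i$ satisfies
\[ \hat h(P)=\frac{[K':\C(Z)]}{[K':K]}\,\hat h_Z(c_i)\geq\frac1{\mu\,\lambda^{k_0}}. \]
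We take the last number as $\varepsilon(d,\lambda)$. This proves Proposition \ref{pro:crit}, and with it Theorem \ref{teo:noninv}. \qed

\section{The decision problem}\label{sec:decision}

Let $\phi$ be a dominant rational map defined over a number field $k_1$, and let $\mathcal I=\C(x,y)^\phi$. We no longer assume that $\phi$ has a first integral. Enlarging the function $c$, we may suppose that it is increasing and also dominates the bound of Theorem \ref{teo:bir}.

\begin{rem}\label{rem:search}
If $\mathcal I$ has transcendence degree two, then $\phi^*$ is an endomorphism of a finite extension of $\mathcal I$, so $\phi$ has finite order. If the transcendence degree is one, then $\mathcal I$ is generated by one function, by L\"uroth's theorem. Any first integral of minimal degree is then a generator.

The existence of a first integral of a given degree amounts to a finite system of polynomial equations and inequations over $k_1$. Elimination decides whether the system has a complex solution, and if so produces one over $\Qbar$.
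\end{rem}

\begin{pro}\label{pro:field}
Suppose that $(d_k)$ is unbounded and that $\phi$ has a first integral. Then it has one of degree at most $e_0\,c(d^{e_0})$, where $e_0=8[k_1:\mathbb Q]^2$.
\end{pro}

\begin{proof}
The field $\mathcal I$ has transcendence degree one. Its algebraic closure in $\C(x,y)$ is $\C(f)$ for some function $f$ whose general level curve is irreducible. The endomorphism $\phi^*$ preserves $\C(f)$ and fixes $\mathcal I$. Hence $f\circ\phi=g\circ f$ for a M\"obius map $g$ of finite order $e$. It is conjugate to $z\mapsto\zeta z$, where $\zeta$ is a root of unity of order $e$.

Every automorphism of $\C$ over $k_1$ preserves $\mathcal I$ and $\C(f)$, and so fixes the conjugacy invariant $\zeta+\zeta^{-1}$ of $g$. Thus $\zeta+\zeta^{-1}\in k_1$, and
\[ \sqrt{e/2}\leq[\mathbb Q(\zeta):\mathbb Q]\leq2[k_1:\mathbb Q]. \]
We get $e\leq e_0$.

Now $f$ is a primitive first integral of $\phi^e$. This map has degree at most $d^e$, and its degree sequence is unbounded because $(d_k)$ is submultiplicative. Theorems \ref{teo:bir} and \ref{teo:noninv} give $\deg f\leq c(d^e)$. Finally, $\mathcal I=\C(f)^g$ is generated by a function of degree $e\deg f$.
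\end{proof}

It remains to recognize the maps with bounded degree sequence, all of which are birational. We use the following known results on a birational map of $\PP^2$.
\begin{itemize}
\item If $(d_k)$ is unbounded, then it grows exponentially, or $\phi$ preserves a pencil of rational curves, or $\phi$ is birationally conjugate to an automorphism of a smooth projective surface \cite[Theorem 0.2]{DF}.
\item If $(d_k)$ is bounded and $\phi$ has infinite order, then $\phi$ is birationally conjugate to $(\alpha x,\beta y)$ or to $(\alpha x,y+1)$, for some $\alpha,\beta\in\C^*$ \cite{BD}.
\item We have $\lim d_k^{1/k}\geq d_2/(4d)$ \cite{Xie}.
\end{itemize}

\begin{lem}\label{lem:bounded}
Given a birational map $\phi$ defined over $\Qbar$, one can decide whether $(d_k)$ is bounded.
\end{lem}

\begin{proof}
We search in parallel for one of the following objects:
\begin{enumerate}
\item an integer $k\geq1$ such that $\phi^k=\mathrm{id}$;
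\item an integer $k\geq 1$ such that $d_{2k}>4d_k$;
\item a birational conjugacy to an automorphism $\chi$ of a smooth projective surface $X$;
\item a birational conjugacy to a map $(g(x),M(x)\cdot y)$, with $g\in\mathrm{PGL}_2(\Qbar)$ and $M\in\mathrm{PGL}_2(\Qbar(x))$.
\end{enumerate}
If (2) never holds, then $d_{2^j}\leq4^jd$ for all $j$, so the growth is not exponential. By the results above, one of the four objects exists over $\C$. It then exists over $\Qbar$, by specialization. So the search terminates.

In case (1) the degrees are bounded. In case (2) they are unbounded, by Xie's inequality applied to $\phi^k$. In case (3), let $A$ be a hyperplane section of $X$. The sequence $(d_k)$ is bounded if and only if the integers $A\cdot(\chi^k)^*A$ are. These satisfy a linear recurrence of order at most the Picard number $10-K_X^2$ of the rational surface $X$. The recurrence is determined by finitely many terms, and the boundedness of its solution can be decided from it.

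In case (4), let $M_k(x)=M(g^{k-1}x)\cdots M(gx)M(x)$. For $z\in\PP^1$ and a matrix $M'$, define
\[ \delta_z(M')=\ord_z\det M'-2\min_{i,j}\ord_zM'_{ij}. \]
This is the distance by which $M'$ moves the standard vertex of the Bruhat--Tits tree at $z$. The sum $\sum_z\delta_z(M_k)$ is twice the degree of $M_k:\PP^1\to\PP^3$. So $(d_k)$ is bounded if and only if these sums are.

Only the $g$-orbits that meet the finite set $S=\{z:\delta_z(M)>0\}$ contribute to them. We can partition $S$ into orbits, because $g$ is conjugate to a translation or to a homothety with algebraic coefficients. We treat each orbit separately.

Suppose that $g^pz=z$. The $p$-th iterate of the map acts by an isometry on the tree at $z$, and the $j$-th power of this isometry moves the standard vertex by $\delta_z(M_{jp})$. An isometry of a tree has bounded orbits if and only if its square does not move a given vertex farther than the isometry itself does \cite{Ser}. So the orbit of $z$ has bounded contribution if and only if $\delta_z(M_{2p})\leq\delta_z(M_p)$.

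Suppose now that the orbit is infinite. Choose $z$ and $p$ such that it meets $S$ only inside $\{z,gz,\dots,g^{p-1}z\}$. Its contribution to the sum is $k\,\delta_z(M_p)+O(1)$, which is bounded if and only if $\delta_z(M_p)=0$. All these conditions can be tested.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
We compute $\lambda$ by elimination. If $\lambda\geq2$, then $(d_k)$ is unbounded. If $\lambda=1$, we decide whether it is bounded by Lemma \ref{lem:bounded}.

If $(d_k)$ is unbounded, we search for first integrals in order of increasing degree, up to the bound of Proposition \ref{pro:field}. If we find none, then $\mathcal I=\C$. Otherwise, the first one that we find generates $\mathcal I$, by Remark \ref{rem:search}.

If $(d_k)$ is bounded, we search in parallel for an integer $k$ with $\phi^k=\mathrm{id}$ and for a conjugacy over $\Qbar$ to $(\alpha x,\beta y)$ or $(\alpha x,y+1)$. One of the two searches terminates, and we conclude as follows.
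\begin{itemize}
\item If $\phi^k=\mathrm{id}$, then $\mathcal I$ is generated by the coefficients of the polynomial $\prod_{j<k}(U-x\circ\phi^j-V\,y\circ\phi^j)$ in the variables $U$ and $V$.
\item The invariants of $(\alpha x,\beta y)$ are generated by the monomials $x^iy^j$ such that $\alpha^i\beta^j=1$. A basis of this lattice of relations is computable, by Masser's bound \cite{Mas}.
\item The invariants of $(\alpha x,y+1)$ are generated by $x^e$ if $\alpha$ is a root of unity of order $e$, and are constant otherwise.
\end{itemize}
In the last two cases we transport the generators by the conjugacy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:semi}]
Let $\phi_1,\dots,\phi_n$ be the maps. We enumerate the semigroup that they generate. Theorem \ref{teo:main} tells us whether a given element has finite order, since this means that its field of invariants has transcendence degree two. A finitely generated torsion group of birational maps of the plane is finite, by a theorem of Cantat \cite{Can}. So we eventually find either that the semigroup is a finite group, or an element $\psi$ of infinite order. In the first case we compute the invariants as in the previous proof.

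In the second case, if $\psi$ has no first integral, then the common invariants are constant. Otherwise we compute a generator $u$ of its invariants. By elimination we write $u=\theta\circ f$, with $\theta$ a rational function of one variable and $f$ of minimal degree. Then $\C(f)$ is algebraically closed in $\C(x,y)$ and contains all common invariants.

If there is a non-constant common invariant, then each $f\circ\phi_i$ is algebraic over $\C(f)$. Thus $f\circ\phi_i=g_i\circ f$ for rational functions $g_i$, a condition that we can test. When it holds, the common invariants are the invariants of $g_1,\dots,g_n$ in $\C(f)$. There are non-constant ones if and only if the $g_i$ are M\"obius maps that generate a finite group. As in the proof of Proposition \ref{pro:field}, a finite subgroup of $\mathrm{PGL}_2(k_2)$ over a number field $k_2$ has order at most $\max(60,16[k_2:\mathbb Q]^2)$. So this last condition is decidable, and the invariants of the finite group are computable.
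\end{proof}

\end{document}
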